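\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\mcl}{\mathcal}
\newcommand{\ol}{\overline}
\newcommand{\ep}{\epsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\CR}{\operatorname{CR}}
\newcommand{\jet}{\operatorname{jet}}
\newcommand{\Tr}{\operatorname{Tr}}
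\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{Exact wrapping probabilities for critical percolation\\ on flat tori and on uniform random maps of genus one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider critical site percolation on the triangular lattice on a flat torus of arbitrary modulus. We compute the scaling limit of the joint law of the number and the homology class of the clusters which wrap around the torus. This proves the formulas predicted by Di Francesco, Saleur, and Zuber (1987) and by Pinson (1994). We also identify the shape of a wrapping interface: it is a loop of $\CLE_6$ in the disk, conditioned on its conformal radius and transported by a Koenigs linearization. The main tool is a trace formula for conformal restriction measures, in which the Dedekind eta function arises as a Jacobian. For bond percolation on a uniform random map of genus one, we show that the probability of $k\geq1$ wrapping clusters converges to $9/(\pi^2k^2\binom{2k}{k})$. This is exactly the average of the flat answer over the modulus of the $\sqrt{8/3}$-Liouville quantum gravity torus.
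\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

The scaling limit of critical percolation is well understood on surfaces with the topology of the disk. On the triangular lattice the interfaces converge to SLE$_6$ and $\CLE_6$ \cite{Smi,CN}. On uniform random planar maps they converge to the same curves, drawn on a $\sqrt{8/3}$-Liouville quantum gravity (LQG) surface \cite{GM,HS}. These proofs explore the configuration starting from a boundary. A closed surface with a handle has no boundary, and its most basic percolation observable is of a new kind: the homology of the clusters.

The goal of this article is to determine the law of this observable on the torus, for both the flat and the random geometry. In the flat case the proof has three steps.
\begin{enumerate}
\item Show that the intensity measure of the interfaces which wind around a cylinder has a scaling limit satisfying conformal restriction.
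\item Prove a trace formula which converts any such measure on a torus into the corresponding measure in the disk, with an explicit Jacobian.
\item Evaluate the resulting quantity in the disk using the law of the conformal radii of $\CLE_6$.
\end{enumerate}

\subsubsection{Percolation on the torus}

Langlands, Pouliot, and Saint-Aubin \cite{LPS} formulated conformal invariance of percolation on general Riemann surfaces, and supported it by measuring the homology of clusters on tori. Pinson \cite{Pin} proposed exact expressions for their probabilities, based on the Coulomb gas partition functions of Di Francesco, Saleur, and Zuber \cite{DSZ}. These expressions play the role of Cardy's formula on the torus, and they are used in precise numerical determinations of percolation thresholds \cite{NZ}. They have been extended to the random cluster model \cite{Arg}, refined to count the wrapping clusters \cite{PM}, and rederived by integrability methods \cite{MKP}. All of these derivations are heuristic, and we are not aware of an earlier proof.

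Two groups of rigorous results are close to ours. Winding laws on the torus are known for some determinantal models, such as dimers \cite{BdT}. For percolation, the Coulomb gas formulas on the \emph{annulus} were proved using LQG by Ang, Remy, and Sun \cite{ARS} and by Sun, Xu, and Zhuang \cite{SXZ}. There the single real modulus is recovered by inverting an integral transform. A torus has a second modulus, the twist, and the dependence on the twist is the main difficulty here.

\subsubsection{Random maps and Liouville quantum gravity}

Uniform quadrangulations of the torus converge to a Brownian surface \cite{BM}. David, Rhodes, and Vargas \cite{DRV} constructed the LQG torus which is meant to describe this limit. For pure gravity its modulus $\tau$ has the law
\begin{equation}\label{eq-drv}
\mathfrak m(d\tau)\ \propto\ |\eta(\tau)|^2(\im\tau)^{-3/2}\,d^2\tau\qquad\text{on }\mathbb H/\mathrm{PSL}_2(\Z),
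\end{equation}
where $\eta$ is the Dedekind function. If the picture of Gwynne and Miller \cite{GM} persists in genus one, then wrapping probabilities on a large random map should be the $\mathfrak m$-averages of the flat ones. We compute the two sides independently and find that they agree.

\subsubsection{Remarks on proof strategy}

Write the torus as $\C^*/q^{\Z}$ and lift a wrapping interface to a loop around $0$. Let $f$ be a Riemann map from $\D$ onto the inside of this loop. Then $\varphi=f^{-1}\circ(qf)$ maps $\D$ into itself, and $\varphi'(0)=q$. It is the Riemann map of a new loop, which lies in $\D$. Conversely, $f$ is recovered from $\varphi$ as the Koenigs solution of $f\circ\varphi=qf$. So loops on the torus are in bijection with loops in the disk of conformal radius $|q|$. The equation $f\circ\varphi=qf$ is triangular in the Taylor coefficients of $f$, with diagonal entries $1-q^j$. We show that the bijection accordingly multiplies the intensity measure by the constant $\prod_{j\geq 1}|1-q^j|^{-2}$. This factor accounts for all of the dependence on the twist.

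Such denominators are familiar from the fixed point formulas of Atiyah and Bott \cite{AtB} and Ruelle \cite{Rue}, and we use the smoothing device of the Kac--Rice formula. The idea of treating percolation interfaces through a restriction measure is due to Werner \cite{Wer}. Our factor is also the product of two Verma characters, in keeping with the Virasoro structure of loop measures studied in \cite{CP,BJ}. We do not use representation theory or LQG.

For random maps we use the nested loop decomposition of Borot, Bouttier, and Guitter \cite{BBG}. Elliptic formulas of the type we obtain are familiar for the $O(n)$ model on random maps \cite{EK,BG}, and an operator with the same spectrum appears in \cite{Budd}.

\subsection{Preliminary definitions}

\subsubsection{Site percolation on a flat torus}

Let $\T=\Z+e^{i\pi/3}\Z$, and identify its sites with the faces of the dual hexagonal lattice. Fix $\tau\in\mathbb H$. Let $w_1^n,w_2^n\in\T$ satisfy $|w_1^n|\to\infty$ and $\tau_n:=w_2^n/w_1^n\to\tau$. Color the hexagons of $\T/(\Z w_1^n+\Z w_2^n)$ black or white independently, with probability $1/2$ each.

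The \emph{interfaces} are the disjoint simple loops which separate black from white. The non-contractible ones are even in number, say $2N^n$. If $N^n\geq1$, they cut the torus into $2N^n$ annuli, each of which contains one \emph{wrapping cluster}, and $N^n$ of these clusters are black. The interfaces then share a primitive homology class $\pm(aw_1^n+bw_2^n)$, and we set $V^n:=\pm(a+b\tau)$. If $N^n=0$, a single cluster carries the whole homology of the torus. We call it the \emph{cross}.

For $v=a+b\tau\in\Lambda:=\Z+\tau\Z$ put $\gcd(v):=\gcd(a,b)$, with $\gcd(0)=0$, and define
\begin{equation}\label{eq-Z}
Z_\tau(v):=\frac{\sqrt{2/3}}{\sqrt{\im\tau}\,|\eta(\tau)|^2}\exp\left(-\frac{2\pi|v|^2}{3\im\tau}\right),\qquad \eta(\tau)=q^{1/24}\prod_{j\geq1}(1-q^j),\qquad q=e^{2\pi i\tau}.
\end{equation}

\subsubsection{Bond percolation on a uniform map}

Let $\mcl M^n$ be a uniform rooted map of genus one with $n$ edges. Keep each edge independently with probability $1/2$, and keep the duals of the other edges. Equivalently, take a uniform rooted bipartite quadrangulation of the torus with $n$ faces and draw a uniform diagonal in each face. Primal and dual clusters are separated by disjoint loops. We write $2\mcl N^n$ for the number of non-contractible loops, so that $\mcl N^n$ counts the primal wrapping clusters.

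\subsubsection{Nested $\CLE_6$}

List the loops of nested $\CLE_6$ in $\D$ which surround $0$, starting with the outermost. For $k\geq1$ let $Y_k=(K,\varphi)$ be the following pair, built from the $2k$th loop. The set $K$ is the union of the loop and the bounded components of its complement. The map $\varphi$ is conformal from $\D$ onto the component containing $0$, with $\varphi(0)=0$ and $\arg\varphi'(0)$ uniform. Such pairs carry the product of the Hausdorff and locally uniform topologies.

\subsection{Main results}

\begin{thm}\label{thm-flat}
The pair $(N^n,V^n)$ converges in law to a limit $(N,V)$ whose law $\PP_\tau$ depends only on $\tau$. For $k\geq1$ and $v\in\Lambda$ with $\gcd(v)=1$,
\begin{equation}\label{eq-main}
\PP_\tau[N=k,\ V=\pm v]=\sum_{l\geq k}(-1)^{l-k}\frac{2l}{l+k}\binom{l+k}{2k}Z_\tau(lv).
\end{equation}
\end{thm}

Summing over $k$ gives the predictions of \cite{Pin} and \cite{DSZ}.

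\begin{cor}\label{cor-pinson}
For $\gcd(v)=1$ we have Pinson's formulas
\begin{align}
\lim_{n\to\infty}\PP[N^n\geq1,\ V^n=\pm v]&=\sum_{l\in\Z}\Big(\cos\frac{2\pi l}{3}-(-1)^l\Big)Z_\tau(lv),\label{eq-pinson1}\\
\lim_{n\to\infty}\PP[\text{there is a black cross}]&=\frac12\sum_{v\in\Lambda}(-1)^{\gcd(v)}Z_\tau(v).\label{eq-pinson2}
\end{align}
Moreover, for each $\theta\in\C$ we have the Di Francesco--Saleur--Zuber formula
\begin{equation}\label{eq-dsz}
\E_\tau\big[(2\cos\theta)^{2N}\big]=\sum_{v\in\Lambda}\cos\big(2\theta\gcd(v)\big)Z_\tau(v).
\end{equation}
\end{cor}

For $\tau=i$ and $v=1$, the right sides of \eqref{eq-pinson1} and \eqref{eq-pinson2} are $0.16941\ldots$ and $0.30952\ldots$.

We also obtain the shape of the interfaces. Identify the $n$th torus with $\C^*/q_n^\Z$, where $q_n=e^{2\pi i\tau_n}$, by the map $z\mapsto e^{2\pi iz/w_1^n}$. On $\{N^n=k,V^n=\pm1\}$ the non-contractible interfaces lift to loops around $0$, and for $k$ of them black is on the inner side. Choose one of these $k$ uniformly and lift it. Let $(K^n,f^n)$ be its filled ring and the Riemann map of its inner domain, with uniform argument (see Section~\ref{sec-rings}).

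\begin{thm}\label{thm-shape}
The conditional law of $Y_k$ given $\varphi'(0)=q$ has a version which is weakly continuous in $q\in\D\setminus\{0\}$. Conditionally on $\{N^n=k,V^n=\pm1\}$, the pair
\[
\big((f^n)^{-1}(q_nK^n),\ (f^n)^{-1}\circ(q_nf^n)\big)
\]
is well defined with probability tending to $1$, and its law converges to this conditional law at $q=e^{2\pi i\tau}$.
\end{thm}

Our last results concern random maps.

\begin{thm}\label{thm-maps}
For each $k\geq1$,
\[
\lim_{n\to\infty}\PP[\mcl N^n=k]=\frac{9}{\pi^2k^2\binom{2k}{k}},\qquad\text{and}\qquad\lim_{n\to\infty}\PP[\mcl N^n=0]=\frac12 .
\]
In particular, the probability of a primal cross converges to $1/4$.
\end{thm}

\begin{cor}\label{cor-lqg}
For each $k\geq0$ we have $\lim_{n\to\infty}\PP[\mcl N^n=k]=\int\PP_\tau[N=k]\,\mathfrak m(d\tau)$, where $\mathfrak m$ is the probability measure \eqref{eq-drv}.
\end{cor}

\subsection{Other models}

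The trace formula (Theorem~\ref{thm-trace}) holds for every conformal restriction measure. The lattice enters only through independence, color symmetry, and the facts listed in Section~\ref{sec-inputs}. We therefore expect the proof to adapt to other percolation models for which conformal invariance is known in planar domains, but we treat only the triangular lattice.

Corollary~\ref{cor-lqg} is an identity between averaged probabilities. We do not prove convergence of the interfaces on $\mcl M^n$, and we neither use nor prove that \eqref{eq-drv} is the law of the modulus of the limit of $\mcl M^n$. We also prove nothing for $\CLE_\kappa$ with $\kappa\neq6$ or for genus at least two.

\subsection{Outline}

Section~\ref{sec-prelim} lists the known results which we need and introduces rings. In Section~\ref{sec-ci} we extend conformal invariance from simply connected domains to annuli and construct the limiting intensity measure. Section~\ref{sec-trace} contains the trace formula and can be read by itself. In Section~\ref{sec-proofs} we prove Theorems~\ref{thm-flat} and~\ref{thm-shape} and Corollary~\ref{cor-pinson}. Section~\ref{sec-maps} treats random maps.

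\section{Preliminaries}\label{sec-prelim}

\subsection{Notational conventions}

We write $\C^*=\C\setminus\{0\}$ and $B_r=\{|z|<r\}$. For a simply connected domain $I\ni0$, $\CR(I)$ is its conformal radius at $0$. An \emph{annulus} is a doubly connected domain with compact closure in $\C^*$ which separates $0$ from $\infty$. We write $\md(A)=h$ if $A$ is conformally equivalent to $R_h:=\{e^{-h}<|z|<1\}$. A \emph{Jordan annulus} is one bounded by two disjoint Jordan curves. Jordan annuli converge if their boundary curves converge uniformly, modulo parameterization. A \emph{circuit} is a self-avoiding cycle of hexagons of one color surrounding $0$.

\subsection{Results on planar percolation}\label{sec-inputs}

We use the following facts on critical percolation on $\delta\T$, where $\delta\in\C^*$ tends to $0$.

\begin{enumerate}
\item[(P1)] \emph{Arm estimates} \cite{SW,Nol}. The Russo--Seymour--Welsh (RSW) estimates hold. Let $r<R$, with $r$ at least a constant times $|\delta|$. The probability of $j$ disjoint monochromatic crossings, not all of one color, between concentric circles of radii $r$ and $R$ is $O((r/R)^{6/5})$ for $j=4$ and $O((r/R)^{5/2})$ for $j=6$. (The sharp exponents are $5/4$ and $35/12$.)

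\item[(P2)] \emph{Conformal invariance} \cite{Smi,CN}; see \cite[Section 2.3]{GPS}. Let $U$ be a bounded simply connected domain with piecewise smooth boundary. A quad is an embedding of $[0,1]^2$ in $U$. The set of quads crossed by black converges in law in the space of Schramm and Smirnov \cite{SS}, and the limit law is conformally invariant. Each crossing event is a continuity set for the limit, and the crossing events of any countable dense family of quads generate the $\sigma$-algebra \cite{SS}.

\item[(P3)] \emph{Factorization} \cite[Theorem 1.19]{SS}. If a smooth arc cuts $U$ into two domains, then the limiting configuration in $U$ is a.s.\ a measurable function of its restrictions to these domains.

\item[(P4)] \emph{Conformal radii} \cite{CN,SSW}. With black boundary conditions in $\D$, the interfaces surrounding $0$ converge in law to the nested $\CLE_6$ loops surrounding $0$. If $D_j$ is the component containing $0$ of the complement of the $j$th loop, then $-\log\CR(D_j)$ is a sum of $j$ independent copies of a variable $B$ with
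\begin{equation}\label{eq-ssw}
\E[e^{-\lambda B}]=\Big(2\cos\big(\pi\sqrt{1/9-4\lambda/3}\big)\Big)^{-1},\qquad\lambda\geq0 .
\end{equation}
The density of $B$ is bounded, continuous, and positive on $(0,\infty)$. We write $\rho_j$ for the density of the sum of $j$ copies.
\end{enumerate}

\subsection{Rings}\label{sec-rings}

Let $\delta_n\in\C^*$ tend to $0$. We consider two \emph{models} of percolation on $\C^*$. The \emph{planar model} is percolation on $\delta_n\T$. The \emph{cylindrical model} is defined when $1\in\delta_n\T$. It is the image of percolation on $\delta_n\T/\Z$ under $z\mapsto e^{2\pi iz}$. On compact subsets of $\C^*$, the estimates (P1) hold for both models at small scales.

An interface $\ell$ is \emph{positive} if it surrounds $0$ and has black on its inner side. Let $H(\ell)$ be the union of the closed hexagons with an edge in $\ell$. We only consider interfaces with $0\notin H(\ell)$. Let $I(\ell)$ and $O(\ell)$ be the components of the complement of $H(\ell)$ in the Riemann sphere which contain $0$ and $\infty$. They are Jordan domains. The \emph{ring} of $\ell$ is the compact set $F(\ell):=\C\setminus(I\cup O)$, and its \emph{filled ring} is $K(\ell):=\C\setminus O$.

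More generally, a \emph{ring} $F$ is the closed set between two weakly nested Jordan curves $\partial I$ and $\partial O$ surrounding $0$. Rings converge if both curves converge uniformly, modulo parameterization.

\begin{lem}\label{lem-rings}
Let $\ell$ be a positive interface.
\begin{enumerate}
\item[(a)] The hexagons of $H(\ell)$ adjacent to $I(\ell)$ form a black circuit $c^+(\ell)$, which $\ell$ and $\partial I(\ell)$ follow in the same cyclic order. The same holds for $O(\ell)$, with a white circuit $c^-(\ell)$.
\item[(b)] If a positive interface $\ell'$ surrounds $\ell$, then $F(\ell')\subset\ol{O(\ell)}$ and $F(\ell)\subset\ol{I(\ell')}$.
\item[(c)] If a white circuit surrounds a black circuit, then there is a positive interface whose ring lies in the union of the two circuits and the region between them.
\end{enumerate}
\end{lem}

\begin{proof}
The hexagons in (a) lie inside $\ell$ and have an edge in $\ell$, so they are black. Suppose one of them met $\partial I$ in two disjoint arcs. Joining these arcs once through the hexagon and once through $I$ gives a Jordan curve disjoint from $\ell$, with hexagons of $H(\ell)$ on both sides. This is impossible, as $\ell$ is connected. So the hexagons form a circuit. They provide disjoint crosscuts between $\ell$ and $\partial I$, which gives the cyclic order.

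For (b), the circuit $c^-(\ell)$ is white and lies inside $\ell'$, so it contains no hexagon of $H(\ell')$. This gives the first inclusion, and the second is symmetric. For (c), take the outer boundary of the cluster of the black circuit.
\end{proof}

For a Jordan annulus $A$, let $M^n(A)$ be the number of positive interfaces with $F(\ell)\subset\ol A$. Let $\mcl W^n$ be the intensity measure of the rings of positive interfaces. The event that a given lattice loop $\ell$ is a positive interface depends only on the hexagons in $H(\ell)$.

\section{Conformal invariance in annuli}\label{sec-ci}

The facts in Section~\ref{sec-inputs} concern simply connected domains, whereas we need to compare a cylinder with a punctured disk. This section proves the following two statements. Their content is widely expected, and we include proofs because we do not know a reference in this form.

\begin{prop}\label{prop-annuli}
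There are continuous functions $p_j:(0,\infty)\to[0,1]$ for $j\geq0$, with continuous mean $\bar p:=\sum_jjp_j$, such that the following holds in either model. If Jordan annuli $A^n$ converge to a Jordan annulus $A$, then
\[
\PP[M^n(A^n)=j]\to p_j(\md A)\qquad\text{and}\qquad\E[M^n(A^n)]\to\bar p(\md A).
\]
Each tail $\sum_{i\geq j}p_i$ is non-decreasing.
\end{prop}

\begin{prop}\label{prop-W}
There is a measure $\mcl W$ on rings with the following properties.
\begin{enumerate}
\item[(a)] In either model, $\int\Psi\,d\mcl W^n\to\int\Psi\,d\mcl W$ for every bounded continuous $\Psi$ which vanishes unless $F$ lies in some fixed compact subset of $\C^*$.
\item[(b)] For each Jordan annulus $A$ we have $\mcl W[F\subset A]=\mcl W[F\subset\ol A]=\bar p(\md A)$.
\item[(c)] If $P:U\to U'$ is a conformal map between bounded simply connected domains with $P(0)=0$, then $P$ maps $\mcl W|_{\{F\subset U\}}$ to $\mcl W|_{\{F\subset U'\}}$.
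\end{enumerate}
\end{prop}

We first prove tightness, then compare two annuli by gluing together simply connected pieces.

\subsection{Tightness}

\begin{lem}\label{lem-tight}
Let $A$ be a Jordan annulus. For large $n$ the variables $M^n(A)$ have uniformly exponential tails. The list of the curves $\partial I(\ell),\partial O(\ell)$ of the interfaces counted by $M^n(A)$ is tight. In any subsequential limit, a.s.\ all of these curves are Jordan curves, and no inner curve equals an outer curve.
\end{lem}

\begin{proof}
The circuits $c^+(\ell)$ are disjoint, so RSW and the van den Berg--Kesten (BK) inequality give the tail bound. If $\partial I(\ell)$ crosses a small round shell $j$ times, then $c^+(\ell)$ contains $j$ disjoint black crossings of essentially the same shell. By RSW and BK, the tightness criterion of Aizenman and Burchard \cite{AB} applies. The curves $\partial O(\ell)$ are treated in the same way.

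Suppose that a limit of inner curves has a double point. Then there is an $r>0$ such that, for each $\ep>0$ and all large $n$, a circuit $c^+(\ell)$ crosses a shell with radii $\ep$ and $r$ four times. This gives four disjoint black arms. By Lemma~\ref{lem-rings}(a), $\ell$ also crosses the shell four times, which gives two disjoint white arms. By (P1) and a union bound over an $\ep$-grid, the probability of such six arms anywhere is $O_r(\ep^{1/2})$. So there are a.s.\ no double points.

If a black and a white circuit have the same limit, then for some $r>0$ at least $c/\ep$ points of an $\ep$-grid have four arms, two of each color, between scales of order $\ep$ and $r$. The expected number of such points is $O_r(\ep^{-4/5})$. So this also has probability zero.
\end{proof}

\subsection{Comparison of two annuli}

\begin{lem}\label{lem-compare}
Let $M^n$ and $\widetilde M^n$ be defined using any two models. If $A$ and $\widetilde A$ are Jordan annuli with $\md A<\md\widetilde A$, then for each $j$,
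\[
\limsup_{n\to\infty}\PP[M^n(A)\geq j]\leq\liminf_{n\to\infty}\PP[\widetilde M^n(\widetilde A)\geq j].
\]
\end{lem}

\begin{proof}
Choose a round annulus $R$ and conformal embeddings $\phi,\widetilde\phi$ of a neighborhood of $\ol R$ with $\ol A\subset\phi(R)$ and $\widetilde\phi(\ol R)\subset\widetilde A$. We take both maps to preserve the inner and outer sides. Let $\omega^n$ and $\widetilde\omega^n$ be the two configurations, pulled back to $R$. We may assume that the upper and lower limits are limits, and we pass to further subsequences freely.

\step{Step 1: coupling.}
Cut $R$ along three radii into sectors $S_1,S_2,S_3$. For $i\in\Z/3\Z$ let $U_i$ be the interior of $\ol S_i\cup\ol S_{i+1}$. Each $U_i$ is simply connected, so by (P2) the restrictions of $\omega^n$ and of $\widetilde\omega^n$ to $U_i$ have the same limit law. Consider a joint subsequential limit of the three restrictions. The configurations in $S_1,S_2,S_3$ are independent. By (P3), the configuration in $U_i$ is a fixed function of those in $S_i$ and $S_{i+1}$. So the joint limit law is the same for the two models.

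Fix a countable dense family of quads in each $U_i$. By the Skorokhod representation theorem, we can couple the models so that a.s.\ the following hold.
\begin{enumerate}
\item[(i)] Each quad in the family is, for large $n$, crossed by black in $\omega^n$ if and only if it is crossed by black in $\widetilde\omega^n$.
\item[(ii)] $M^n(A)$ is eventually constant, and the corresponding curves converge as in Lemma~\ref{lem-tight}.
\item[(iii)] For each $r>0$ there is an $\ep>0$ such that, for large $n$, there is no point at which $\widetilde\omega^n$ has six arms, not all of one color, between scales $\ep$ and $r$.
\end{enumerate}
For (iii) we use that, by (P1), the smallest $\ep$ for which such arms occur is bounded away from $0$ in probability. By duality, (i) also transfers white crossings.

\step{Step 2: transferring one circuit.}
Let $\gamma\subset R$ be one of the limit curves in (ii), say a limit of black circuits. By the Schoenflies theorem, $\gamma$ is the core of an embedding $\Gamma:(\R/m\Z)\times[-1,1]\to R$. Take $m$ large and the collar thin, so that for each $a\in\Z$ the set $\Gamma([a-1,a+3]\times[-1,1])$ lies in some $U_i$. For small $\zeta>0$, put $Q_a:=\Gamma([a,a+2]\times[-\zeta,\zeta])$. For large $n$, the circuit of $\omega^n$ crosses a slightly longer and thinner quad lengthwise. Applying (i) to a quad in between shows that $\widetilde\omega^n$ has a lengthwise black crossing of $Q_a$.

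The crossings of $Q_a$ and $Q_{a+1}$ both contain lengthwise crossings of the overlap $Q_a\cap Q_{a+1}$. Suppose these are not joined by black hexagons meeting the overlap. Then a white lengthwise crossing lies between them. All three crossings pass through $\Gamma(\{a+\frac32\}\times[-\zeta,\zeta])$, whose diameter tends to $0$ with $\zeta$, and they reach a fixed distance from it in both directions. This gives six arms, contradicting (iii) if $\zeta$ is small. So consecutive crossings are joined. Hence, for each small $\zeta$ and all large $n$, $\widetilde\omega^n$ has a black circuit in $\Gamma((\R/m\Z)\times[-2\zeta,2\zeta])$.

\step{Step 3: ordering the circuits.}
Suppose that $M^n(A)\geq j$ for large $n$. By Lemma~\ref{lem-rings}(b) we have $2j$ weakly nested limit curves, alternately white and black, starting with white on the outside. Consecutive curves are distinct by Lemma~\ref{lem-tight}, so some point lies strictly between them. The corresponding circuits of $\widetilde\omega^n$ from Step 2 have opposite colors, so they are disjoint. For small $\zeta$ the same point lies between them. Thus the $2j$ new circuits are nested in the original order, and Lemma~\ref{lem-rings}(c) gives $\widetilde M^n(\widetilde A)\geq j$ for large $n$.
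\end{proof}

\subsection{Proofs of Propositions~\ref{prop-annuli} and~\ref{prop-W}}

\begin{proof}[Proof of Proposition~\ref{prop-annuli}]
Work first in a cylindrical model, and let $0<h'-h<1/2$. An interface counted by $M^n(R_{h'})$ but not by $M^n(R_h)$ satisfies $\log\min_F|z|\in[-h',-h)$. For large $n$, lattice translations of the cylinder move this window to at least $c/(h'-h)$ disjoint windows within a bounded range. By translation invariance and Lemma~\ref{lem-tight},
\[
\limsup_{n\to\infty}\E[M^n(R_{h'})-M^n(R_h)]\leq C(h'-h),
\]
with $C$ locally bounded in $h$. Together with Lemma~\ref{lem-compare}, this shows that the law and the mean of $M^n(R_h)$ converge, and that the limits are continuous and monotone in $h$. For general $A^n\to A$, the annuli $A^n$ eventually lie between two fixed Jordan annuli whose moduli are as close as we like to $\md A$. Applying Lemma~\ref{lem-compare} on both sides, and using the exponential tails, completes the proof.
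\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-W}]
By Lemma~\ref{lem-tight}, $\mcl W^n$ has subsequential limits in the sense of (a), and they are measures on rings. By Proposition~\ref{prop-annuli} and the continuity of $\bar p$, each limit satisfies (b). By exhaustion, $\mcl W[F\subset A]=\bar p(\md A)$ for every annulus of finite modulus.

The events $\{F\subset A\}$ have finite measure. With the empty event they form a $\pi$-system, since at most one component of the intersection of two annuli separates $0$ from $\infty$, and such a component is an annulus. Countably many of these events separate rings and cover the space, so they generate the Borel $\sigma$-algebra. Hence the limit is unique, which proves (a). The two measures in (c) agree on these events because $P$ preserves moduli.
\end{proof}

\section{A trace formula for conformal restriction measures}\label{sec-trace}

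Let $\mcl X$ be the set of pairs $X=(K,f)$, where $K\subset\C$ is compact and $f:\D\to K$ is univalent with $f(0)=0$. We use the Hausdorff topology for $K$ and the locally uniform topology for $f$. Put $\mcl X_\lambda:=\{X:f'(0)=\lambda\}$. The set $\{X\in\mcl X_\lambda:K\subset\ol B_R\}$ is compact. If $P$ is univalent near $K$ and $P(0)=0$, we write $P\cdot X:=(P(K),P\circ f)$. In particular $\lambda X$ is defined for $\lambda\in\C^*$.

\begin{defn}\label{def-shape}
A \emph{shape measure} is a Borel measure $\mcl S$ on $\mcl X_1$ which is finite on each set $\{K\subset B_R\}$ and has the following property. Each conformal map $P:U\to U'$ between bounded simply connected domains, with $P(0)=0$ and $P'(0)=1$, maps $\mcl S|_{\{K\subset U\}}$ to $\mcl S|_{\{K\subset U'\}}$. We write $\mcl S_\lambda$ for the image of $\mcl S$ under $X\mapsto\lambda X$.
\end{defn}

By scaling, $\mcl S_\lambda$ has the same invariance property. Fix $q$ with $0<|q|<1$. If $qK\subset f(\D)$, define
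\[
\Phi_q(X):=f^{-1}\cdot(qX)=\big(f^{-1}(qK),\ f^{-1}\circ(qf)\big)\in\mcl X_q .
\]
This does not change when $X$ is replaced by $\lambda X$.

\begin{thm}\label{thm-trace}
For every shape measure $\mcl S$, the image of $\mcl S|_{\{qK\subset f(\D)\}}$ under $\Phi_q$ is
\[
\prod_{j\geq1}|1-q^j|^{-2}\ \mcl S_q|_{\{K\subset\D\}} .
\]
\end{thm}

The map $\Phi_q$ acts on $qX$ by a conformal map, and a fixed conformal map would preserve the measure. The constant appears because this map depends on $X$. We first replace $f$ by a Taylor polynomial, so that the dependence is through finitely many parameters.

\begin{proof}
Let $\Psi$ be a continuous function on $\mcl X_q$ which vanishes unless $K\subset\ol B_r$, where $r<1$. It suffices to compare the integrals of such functions. Fix $r'\in(r,1)$.

\step{Step 1: polynomial approximation.}
For $a\in\C^m$ put $P_a(z):=z+a_1z^2+\dots+a_mz^{m+1}$. For a holomorphic function $f$, let $\jet(f)\in\C^m$ list its coefficients of $z^2,\dots,z^{m+1}$. The univalent maps on $\D$ with $f(0)=0$ and $f'(0)=1$ form a compact family. So $P_{\jet(f)}\to f$ locally uniformly as $m\to\infty$, uniformly over the family. For large $m$ we can therefore choose a bounded open neighborhood $\mcl A\subset\C^m$ of the compact set of their jets such that $P_a$ is univalent on $B_{r'}$ for all $a\in\mcl A$.

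For $P$ univalent on $B_{r'}$ with $P(0)=0$ and $P'(0)=1$, and for $X\in\mcl X_1$, define
\[
\Psi_P(X):=\Psi\big(P^{-1}\cdot(qX)\big)\ \text{ if }qK\subset P(B_{r'}),\qquad\Psi_P(X):=0\ \text{ otherwise}.
\]
This function vanishes unless $qK\subset P(\ol B_r)$. It follows that it is jointly continuous in $(P,X)$. It is also bounded, and it vanishes unless $K$ lies in a ball which does not depend on $P$.

Let $\chi_\ep$ be a continuous probability density on $\C^m$ supported in the ball of radius $\ep$. Writing $Y=(L,\varphi)$ for a point of $\mcl X_q$, consider
\[
\mcl I_\ep:=\int_{\mcl A}da\int\Psi(Y)\,\chi_\ep\Big(a-\jet\big(q^{-1}P_a\circ\varphi\big)\Big)\,\mcl S_q(dY).
\]
We evaluate $\mcl I_\ep$ in two ways.

\step{Step 2: integrating over $a$ first.}
Fix $Y$ with $\Psi(Y)\neq0$. Then $\varphi$ maps $\D$ into itself and $\varphi'(0)=q$. The map
\[
T_\varphi:a\mapsto a-\jet(q^{-1}P_a\circ\varphi)
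\]
is affine on $\C^m$. Since $q^{-1}a_j\varphi(z)^{j+1}=q^ja_jz^{j+1}+O(z^{j+2})$, its linear part is triangular, with diagonal entries $1-q^j$ for $1\leq j\leq m$. Its entries are bounded uniformly in $\varphi$, and hence so are those of its inverse.

By Koenigs' theorem there is a univalent $f_\varphi$ on $\D$ with $f_\varphi(0)=0$, $f_\varphi'(0)=1$, and $f_\varphi\circ\varphi=qf_\varphi$. So $T_\varphi$ vanishes at $\jet(f_\varphi)$. For small $\ep$, uniformly in $Y$, the support of $\chi_\ep\circ T_\varphi$ is therefore contained in $\mcl A$. A linear change of variables gives
\begin{equation}\label{eq-first}
\mcl I_\ep=\prod_{j=1}^m|1-q^j|^{-2}\int\Psi\,d\mcl S_q .
\end{equation}

\step{Step 3: using conformal restriction first.}
Fix $a\in\mcl A$. By Definition~\ref{def-shape}, the map $Y\mapsto X=q^{-1}(P_a\cdot Y)$ takes $\mcl S_q|_{\{L\subset B_{r'}\}}$ to $\mcl S|_{\{qK\subset P_a(B_{r'})\}}$. Under this map $f=q^{-1}P_a\circ\varphi$. Hence
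\[
\mcl I_\ep=\int\mcl S(dX)\int_{\mcl A}\Psi_{P_a}(X)\,\chi_\ep\big(a-\jet(f)\big)\,da .
\]
By Step 1 and dominated convergence,
\begin{equation}\label{eq-second}
\lim_{\ep\to0}\mcl I_\ep=\int\Psi_{P_{\jet(f)}}(X)\,\mcl S(dX).
\end{equation}

Now equate \eqref{eq-first} and \eqref{eq-second} and let $m\to\infty$. By dominated convergence again, the right side of \eqref{eq-second} tends to $\int\Psi_f(X)\,\mcl S(dX)$. Since $\Psi$ vanishes unless $K\subset\ol B_r$, this is the integral of $\Psi\circ\Phi_q$ over $\{qK\subset f(\D)\}$.
\end{proof}

\section{Proofs of the main theorems for flat tori}\label{sec-proofs}

We first extract a shape measure from $\mcl W$. We then express $\CLE_6$ loops in the disk and interfaces on the torus in terms of this one measure. Throughout, $t:=-\log|q|$.

\subsection{The shape measure and the disk}

To a ring we associate the pair $X=(K,f)$, where $K$ is the filled ring and $f:\D\to I$ is conformal with $f(0)=0$ and $\arg f'(0)$ uniform. Let $\widehat{\mcl W}$ be the measure on $\mcl X$ obtained in this way from $\mcl W$.

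\begin{lem}\label{lem-shape}
There is a shape measure $\mcl S$ such that $\widehat{\mcl W}=\int_{\C^*}\mcl S_\lambda\,\frac{d^2\lambda}{2\pi|\lambda|^2}$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop-W}(c), $\widehat{\mcl W}$ is invariant under $X\mapsto\lambda X$ for all $\lambda\in\C^*$. So it has the stated form, with $\mcl S$ the image of $\widehat{\mcl W}|_{\{1\leq|f'(0)|<e\}}$ under $X\mapsto X/f'(0)$. By the Koebe quarter theorem and Proposition~\ref{prop-W}(b), $\mcl S$ is finite on $\{K\subset B_R\}$.

Let $P:U\to U'$ be as in Definition~\ref{def-shape}, and let $\Psi$ be bounded, continuous, and zero unless $K$ lies in a fixed compact subset of $U'$. The map $P$ preserves $f'(0)$. So Proposition~\ref{prop-W}(c) gives $\int_{\{K\subset U\}}\Psi(P\cdot X)\,\mcl S_\lambda(dX)=\int\Psi\,d\mcl S_\lambda$ for a.e.\ $\lambda$. Both sides are continuous in $\lambda$, so the identity holds at $\lambda=1$.
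\end{proof}

For $k\geq1$ and $0<|q|<1$, define a finite measure on $\mcl X_q$ by
\begin{equation}\label{eq-Q}
\mcl Q_{k,q}(dX):=\one_{\{K\subset\D\}}\,p_{k-1}\big(\md(\D\setminus K)\big)\,\mcl S_q(dX).
\end{equation}

\begin{lem}\label{lem-disk}
The law of $Y_k$ is $\int_\D\mcl Q_{k,q}\frac{d^2q}{2\pi|q|^2}$. For every $q$ the total mass of $\mcl Q_{k,q}$ is $\rho_{2k}(t)$, and $q\mapsto\mcl Q_{k,q}$ is weakly continuous.
\end{lem}

\begin{proof}
Use the planar model, and recolor black all hexagons which are not contained in $\ol\D$. The interfaces surrounding $0$ then alternate, and the even-numbered ones are exactly the positive interfaces of the original configuration with $F\subset\ol\D$. By Lemma~\ref{lem-rings}(b), a positive interface $\ell$ is the $k$th of these if and only if $M^n(\D\cap O(\ell))=k-1$. This count does not depend on the hexagons in $H(\ell)$. So the ring of the $2k$th interface has the law
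\[
\one_{\{F\subset\ol\D\}}\,\PP[M^n(\D\cap O)=k-1]\,\mcl W^n(dF).
\]
Test this against a function supported where $\CR(I)$ is bounded below, and apply Propositions~\ref{prop-annuli} and~\ref{prop-W}. By Proposition~\ref{prop-W}(b), rings touching $\partial\D$ do not contribute. By (P4) and the Carath\'eodory kernel theorem, the limit of the associated pair is $Y_k$. Lemma~\ref{lem-shape} now gives the first assertion.

The total mass $\Xi_k(t)$ of $\mcl Q_{k,q}$ depends only on $|q|$, since the weight in \eqref{eq-Q} is rotation invariant. By (P4), $\Xi_k=\rho_{2k}$ a.e. The sum $\sum_{j\geq k}\Xi_j$ is non-decreasing in $t$, by the last assertion of Proposition~\ref{prop-annuli}. The sum $\sum_{j\geq k}\rho_{2j}$ is continuous, because $\rho_{j+1}(t)\leq\|\rho_1\|_\infty\int_0^t\rho_j$ and these bounds are summable. So the two sums agree everywhere, and $\Xi_k=\rho_{2k}$ everywhere.

In particular $\mcl S[K\subset B_{e^t}]=\sum_j\Xi_j(t)$ is continuous in $t$, so $\max_K|z|$ has no atoms under $\mcl S$. Weak continuity follows by dominated convergence.
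\end{proof}

\subsection{The torus}

We use the cylindrical model with $\delta_n=1/w_1^n$. Its quotient by $q_n^\Z$ is the $n$th torus. Let $E^n_k:=\{N^n=k,\ V^n=\pm1\}$. On $E_k^n$, each of the $k$ positive interfaces has a unique lift $\ell$ with $|q_n|<\CR(I(\ell))\leq1$. Let $X_\ell$ be the associated pair.

\begin{lem}\label{lem-torus}
The laws of $(N^n,V^n)$ are tight. With probability tending to $1$, on $E_k^n$ all of the pairs $\Phi_{q_n}(X_\ell)$ are defined. For bounded continuous $\Psi$ on $\mcl X$,
\begin{equation}\label{eq-torus}
\lim_{n\to\infty}\E\Big[\one_{E_k^n}\sum_\ell\Psi\big(\Phi_{q_n}(X_\ell)\big)\Big]=t\prod_{j\geq1}|1-q^j|^{-2}\int\Psi\,d\mcl Q_{k,q}.
\end{equation}
\end{lem}

\begin{proof}
\step{Step 1: excluding degenerate rings.}
We measure distances with the flat metric $|dz/z|$. By RSW, BK, and \cite{AB}, the number of non-contractible interfaces is tight, and so is the number of arcs of a fixed small diameter needed to traverse them. It follows that their homology class and the diameters of their lifts are tight.

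Apply Lemma~\ref{lem-rings}(b) to the periodic lift of the configuration. It gives $q_nF(\ell)\subset\ol{I(\ell)}$. Suppose that $F(\ell)$ and $q_nF(\ell)$ are within distance $\ep$ of each other. Then $\ell$, $q_n\ell$, and an interface between them all come within $O(\ep)$ of one point. This gives six arms of alternating colors on the torus, from scale $O(\ep)$ to a fixed scale. By (P1) this has probability $O(\ep^{1/2})$ for large $n$.

Let $\mcl G^n_\ep$ be the set of rings of diameter less than $1/\ep$ such that $q_nF\subset I$, the distance from $F$ to $q_nF$ exceeds $\ep$, and $|q_n|<\CR(I)\leq1$. We have shown that restricting the sum in \eqref{eq-torus} to $\mcl G_\ep^n$ makes an error which tends to $0$ as $n\to\infty$ and then $\ep\to0$.

\step{Step 2: passing to the limit.}
A lattice ring in $\mcl G_\ep^n$ embeds in the torus. So a lattice loop with such a ring projects to a positive interface with the same probability as in the cylindrical model. Given that it does, the rest of the torus is the annulus $I\cap q_nO$, and it carries independent percolation. By Lemma~\ref{lem-rings}(b), $N^n-1$ is the number of positive interfaces with ring in the closure of this annulus. Hence the restricted expectation equals
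\[
\int_{\mcl G_\ep^n}\Psi\big(\Phi_{q_n}(X)\big)\,\PP[M^n(I\cap q_nO)=k-1]\,d\mcl W^n,
\]
where we also average over $\arg f'(0)$.

Define $\mcl G_\ep$ using $q$ in place of $q_n$. For all but countably many $\ep$, its boundary is $\mcl W$-null; for the condition on $\CR(I)$ this follows from Lemma~\ref{lem-shape}. By Propositions~\ref{prop-annuli} and~\ref{prop-W}, we can let $n\to\infty$ and then $\ep\to0$. So the limit in \eqref{eq-torus} equals
\[
\int\one_{\{|q|<|f'(0)|\leq1\}}\,\one_{\{qK\subset f(\D)\}}\,\Psi(\Phi_q(X))\,p_{k-1}\big(\md(f(\D)\setminus qK)\big)\,\widehat{\mcl W}(dX).
\]

\step{Step 3: applying the trace formula.}
Apart from the first indicator, the integrand is invariant under $X\mapsto\lambda X$. By Lemma~\ref{lem-shape}, the integral equals $t$ times the corresponding integral against $\mcl S$. Write $\Phi_q(X)=(L,\varphi)$. The map $f$ takes $\D\setminus L$ conformally onto $f(\D)\setminus qK$, so these annuli have the same modulus. Theorem~\ref{thm-trace} and the definition \eqref{eq-Q} now give \eqref{eq-torus}.
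\end{proof}

\subsection{Proofs of Theorems~\ref{thm-flat} and~\ref{thm-shape} and Corollary~\ref{cor-pinson}}

\begin{proof}[Proof of Theorem~\ref{thm-shape}]
By Lemma~\ref{lem-disk}, $\mcl Q_{k,q}/\rho_{2k}(t)$ is a weakly continuous version of the conditional law. The convergence follows on dividing \eqref{eq-torus} by the same identity with $\Psi=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-flat}]
Put $\widetilde\rho_{2k}(t):=e^{-t/12}\rho_{2k}(t)$. We have $\prod_j|1-q^j|^{-2}=e^{-t/12}|\eta(\tau)|^{-2}$. So Lemmas~\ref{lem-disk} and~\ref{lem-torus}, with $\Psi=1$, give
\begin{equation}\label{eq-density}
\lim_{n\to\infty}\PP[N^n=k,\ V^n=\pm1]=\frac{t\,\widetilde\rho_{2k}(t)}{k\,|\eta(\tau)|^2},\qquad t=2\pi\im\tau .
\end{equation}
By \eqref{eq-ssw} with $\lambda=s+1/12$, for $s>0$,
\begin{equation}\label{eq-laplace}
\int_0^\infty e^{-st}\widetilde\rho_{2k}(t)\,dt=\big(2\cosh(2\pi\sqrt{s/3})\big)^{-2k}=\sum_{l\geq k}(-1)^{l-k}\binom{l+k-1}{2k-1}e^{-4\pi l\sqrt{s/3}} .
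\end{equation}
The series converges absolutely, and $e^{-b\sqrt s}$ is the Laplace transform of $\frac{b}{2\sqrt\pi}t^{-3/2}e^{-b^2/4t}$. Inverting term by term gives
\[
\frac{t\,\widetilde\rho_{2k}(t)}{|\eta(\tau)|^2}=\sum_{l\geq k}(-1)^{l-k}\binom{l+k-1}{2k-1}\,l\,Z_\tau(l).
\]
Since $\frac lk\binom{l+k-1}{2k-1}=\frac{2l}{l+k}\binom{l+k}{2k}$, this proves \eqref{eq-main} for $v=1$.

For a general primitive $v=a+b\tau$, complete $aw_1^n+bw_2^n$ to a basis of the period lattice. This replaces $\im\tau$ by $\im\tau/|v|^2$ and leaves $\sqrt{\im\tau}\,|\eta(\tau)|^2$ unchanged, which gives \eqref{eq-main}. By the tightness in Lemma~\ref{lem-torus}, $\PP[N^n=0]$ converges to the remaining mass.
\end{proof}

To find this remaining mass we need a classical theta function identity. For $r>0$ put
\[
\vartheta(r):=\frac{\sqrt r}{\sqrt{\im\tau}\,|\eta(\tau)|^2}\sum_{v\in\Lambda}e^{-\pi r|v|^2/\im\tau}.
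\]

\begin{lem}\label{lem-euler}
We have $\sum_{v\in\Lambda}\cos\big(\tfrac{2\pi}3\gcd(v)\big)Z_\tau(v)=\frac12\big(\vartheta(6)-\vartheta(2/3)\big)=1$.
\end{lem}

\begin{proof}
The first equality holds because $\cos(\frac{2\pi}3\gcd(v))=\frac32\one_{\{v\in3\Lambda\}}-\frac12$. Poisson summation in the first coordinate of $v$ gives
\[
|\eta|^2\vartheta(r)=\sum_{a,b\in\Z}q^{(a+rb)^2/4r}\,\bar q^{\,(a-rb)^2/4r}.
\]
Let $\Theta_j:=\sum_{u\equiv j\ (12)}q^{u^2/24}$, so that $\Theta_j=\Theta_{-j}$. The last display reads $|\eta|^2\vartheta(6)=\sum_j\Theta_j\ol{\Theta_j}$ and $|\eta|^2\vartheta(2/3)=\sum_j\Theta_j\ol{\Theta_{5j}}$, with sums over $j\in\Z/12\Z$. If $j$ is divisible by $2$ or $3$, then $5j\equiv\pm j$. So the difference of the two sums is $2|\Theta_1-\Theta_5|^2$. Euler's pentagonal number theorem states that $\Theta_1-\Theta_5=\eta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-pinson}]
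The coefficients in \eqref{eq-main} are those of the Chebyshev polynomials: for $l\geq1$,
\[
2\cos(2l\theta)=\sum_{k=0}^l(-1)^{l-k}\frac{2l}{l+k}\binom{l+k}{2k}(2\cos\theta)^{2k}.
\]
The sum of the absolute values of these terms grows at most exponentially in $l$, so we may interchange sums below. For primitive $v$ we get
\begin{equation}\label{eq-sector}
\E_\tau\big[(2\cos\theta)^{2N};\,N\geq1,\,V=\pm v\big]=\sum_{l\in\Z}\big(\cos(2l\theta)-(-1)^l\big)Z_\tau(lv).
\end{equation}
Taking $\theta=\pi/3$ gives \eqref{eq-pinson1}. Summing \eqref{eq-pinson1} over $\pm v$ and using Lemma~\ref{lem-euler} gives $\PP_\tau[N=0]=\sum_{v\in\Lambda}(-1)^{\gcd(v)}Z_\tau(v)$. Color symmetry then gives \eqref{eq-pinson2}. Adding $\PP_\tau[N=0]$ to the sum of \eqref{eq-sector} over $\pm v$ gives \eqref{eq-dsz}.
\end{proof}

\section{The case of random maps}\label{sec-maps}

In this section we prove Theorem~\ref{thm-maps} and Corollary~\ref{cor-lqg}. The weight of $k$ wrapping clusters is again a trace, and this time it can be computed exactly before taking a limit. Let $m_n$ be the number of rooted maps of genus one with $n$ edges. By \cite{BC}, $m_n\sim12^n/24$. Define
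\[
G_k(g):=\sum_{n\geq1}\frac{m_n}{2n}\,\PP[\mcl N^n=k]\,g^n .
\]
This counts unrooted percolated maps, with weight $g/2$ per edge, divided by the number of automorphisms. Let $\mathbf K(\mu)$ and $\mathbf K'(\mu)$ be the complete elliptic integrals with modulus $\mu$.

\begin{prop}\label{prop-exact}
For small $g>0$ put $s:=\sqrt{1-12g}$, and define $\mu\in(0,1)$ and $L>0$ by
\begin{equation}\label{eq-mu}
\frac{4\mu^2}{(1+\mu^2)^2}=J(s):=\frac{4s^3(s+2)}{3(3-s^2)^2},\qquad L:=2\pi\frac{\mathbf K(\mu)}{\mathbf K'(\mu)}.
\end{equation}
Then for $k\geq1$ we have $G_k(g)=\frac1{2k}\sum_{m\geq1}\big(2\cosh(mL)\big)^{-2k}$.
\end{prop}

For example, this gives $G_1(g)=\frac18g^2+\frac{13}8g^3+\cdots$, as one can confirm by listing the $1+20$ rooted maps with at most three edges.

\subsection{The generating function}

We recall the nested loop decomposition \cite{BBG}. The diagonals cut the quadrangulation into triangles, to which we give the weight $\zeta:=\sqrt{g/2}$. Each loop runs through a necklace of triangles, with $i$ diagonals on one side and $j$ on the other. Up to rotation, the total weight of such necklaces is $R_{ij}:=\frac1{i+j}\binom{i+j}i\zeta^{i+j}$. Primal and dual clusters play symmetric roles.

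Let $W_j$ be the weight of the planar configurations filling a rooted boundary of length $j$, with $W_0=1$. Put $W(x):=\sum_{j\geq0}W_jx^{-j-1}$. Then $W_j$ is the partition function of planar maps with root face of degree $j$ in which every other face of degree $i$ has weight $\omega_i:=i\sum_{j\geq0}R_{ij}W_j$. Summing the binomial series gives $\sum_i\omega_ix^{i-1}=W(1/\zeta-x)$.

For small $g$ we have $\omega_i\leq(C\zeta)^i$, and two standard facts on Boltzmann planar maps apply; see \cite[Chapter 3]{Eyn} and \cite{BBG}. First, there is an interval $\mcl C=[\alpha-2\beta,\alpha+2\beta]$, close to $[-2,2]$, such that $W$ is analytic off $\mcl C$, has continuous boundary values, and satisfies
\begin{equation}\label{eq-cut}
W(x+i0)+W(x-i0)=x-\sum_i\omega_ix^{i-1}=x-W(1/\zeta-x),\qquad x\in\mcl C .
\end{equation}
Second, the partition function of planar maps with two distinct rooted faces, of degrees $i$ and $j$, is
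\begin{equation}\label{eq-cyl}
C_{ij}=\sum_{m\geq1}m\int x^i\,d\sigma_m\int x^j\,d\sigma_m .
\end{equation}
Here $\sigma_m$ is the image of $\pi^{-1}\cos(m\theta)\,d\theta$ on $[0,\pi]$ under $x=\alpha+2\beta\cos\theta$.

\begin{proof}[Proof of Proposition~\ref{prop-exact}]
\step{Step 1: the transfer operator.}
If $\mcl N^n=k$, the torus is a cyclic chain of $2k$ clusters and $2k$ necklaces. Each cluster is a planar map with two distinguished faces, whose other faces are filled in with the weights $\omega_i$. There are $2k$ ways to choose a primal cluster to start from and a direction along the chain. Cutting along the $4k$ boundaries therefore gives
\[
2k\,G_k=\Tr\big((CR)^{2k}\big),\qquad C=(C_{ij})_{i,j\geq1},\quad R=(R_{ij})_{i,j\geq1}.
\]
On signed measures of total mass zero on $\mcl C$, consider the bilinear forms $\mcl E_0$ and $\mcl E_1$ with kernels $-\log|x-y|$ and $-\log|1/\zeta-x-y|$. The second kernel equals $\sum_{i,j\geq1}R_{ij}x^iy^j$, up to functions of one variable. The measures $\sigma_m$ are an orthogonal basis for $\mcl E_0$, with $\mcl E_0(\sigma_m,\sigma_m)=1/(2m)$. By \eqref{eq-cyl}, $2k\,G_k=\Tr((\mcl T/2)^{2k})$, where $\mcl T$ is the operator which represents $\mcl E_1$ in the inner product $\mcl E_0$.

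\step{Step 2: the spectrum.}
Let $\mcl C^*:=1/\zeta-\mcl C$ be the mirror image of $\mcl C$. Map the complement of $\mcl C\cup\mcl C^*$ in the sphere conformally to a cylinder $\{(\theta,y)\in(\R/2\pi\Z)\times\R:|y|<L/2\}$, with $\mcl C$ at $y=L/2$. We choose the map so that the mirror reflection is $y\mapsto-y$ and complex conjugation is $\theta\mapsto-\theta$. The harmonic functions
\[
\cos(m\theta)\frac{\cosh(my)}{\sinh(mL/2)}\qquad\text{and}\qquad\cos(m\theta)\frac{\sinh(my)}{\cosh(mL/2)}
\]
extend continuously across the slits, and they have the same normal derivative on $\mcl C$. So, up to additive constants, they are the logarithmic potentials of $\nu_m+\nu_m^*$ and $\nu_m-\nu_m^*$. Here $\nu_m$ is a fixed multiple of $m\cos(m\theta)\,d\theta$ on $\mcl C$, and $\nu_m^*$ is its mirror image. Comparing the values of the two functions on $\mcl C$ gives
\[
\mcl T\nu_m=\frac{\coth(mL/2)-\tanh(mL/2)}{\coth(mL/2)+\tanh(mL/2)}\,\nu_m=\frac{\nu_m}{\cosh(mL)} .
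\]
The measures $\nu_m$ for $m\geq1$ are complete, so we obtain the stated formula for $G_k$.

Put $c:=1/(2\zeta)$ and $u:=x-c$. In the variable $u$ the slits are $[-b,-a]$ and $[a,b]$, for some $0<a<b$. Uniformization by Jacobi's function $\operatorname{sn}$ gives $L=2\pi\mathbf K(\mu)/\mathbf K'(\mu)$ with $\mu=a/b$. It remains to find $a/b$.

\step{Step 3: the endpoints.}
Let $w(u):=u+c/3-W(u+c)$. Then \eqref{eq-cut} becomes $w(u+i0)+w(u-i0)+w(-u)=0$ on $[-b,-a]$. Hence the three functions $w(u)$, $w(-u)$, and $-w(u)-w(-u)$ are permuted across each slit. They are thus the roots of a cubic $w^3-S_2w-S_3$ with entire coefficients. In terms of the odd and even parts $w_o$ and $w_e$ of $w$,
\[
S_2=w_o^2+3w_e^2,\qquad S_3=2w_e(w_o^2-w_e^2).
\]
At infinity, $w_o=u-u^{-1}+O(u^{-3})$ and $w_e=c/3+O(u^{-2})$. So $S_2=u^2-2+c^2/3$, and $S_3-2cu^2/3$ is constant.

At $u=0$ we have $w_o=0$, and $w_e>0$ when $g$ is small. Since $6/c^2=12g$, the value of $S_2(0)$ gives $w_e(0)=cs/3$. Thus $S_3(0)=-2(cs/3)^3$. With $u^2=c^2\xi$, the discriminant of the cubic is
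\[
4S_2^3-27S_3^2=4c^6\xi\Big(\xi^2-(3-s^2)\xi+\tfrac13s^3(s+2)\Big).
\]
It vanishes at $u=-a$ and at $u=-b$, where two roots coincide. Therefore $a^2+b^2=c^2(3-s^2)$ and $a^2b^2=c^4s^3(s+2)/3$, which gives \eqref{eq-mu}.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm-maps} and Corollary~\ref{cor-lqg}}

We use the elementary evaluations
\begin{equation}\label{eq-beta}
\int_0^\infty(2\cosh u)^{-2k}\,du=\frac1{2k\binom{2k}k},\qquad\sum_{k\geq1}\frac1{k^2\binom{2k}k}=\frac{\pi^2}{18}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm-maps}]
Let $G$ be either $G_k$ or $\sum_{k\geq1}G_k$. By Proposition~\ref{prop-exact}, $G=\sum_{m\geq1}\psi(mL)$, where $\psi(u)$ is $\frac1{2k}(2\cosh u)^{-2k}$ or $-\frac12\log(1-(2\cosh u)^{-2})$, respectively. In both cases $\psi$ is even and analytic off $\{iy:|y|\geq\pi/3\}$, and it decays exponentially in $|\re u|$.

\step{Step 1: analytic continuation.}
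Let $\Delta:=\{|g|<1/10\}\setminus[1/12,\infty)$. On $\Delta$ we have $\re s>0$ and $|s|^2<3$. Since
\[
1-J(s)=\frac{(1-s)(3+s)^3}{3(3-s^2)^2},
\]
the function $J$ omits $0$, $1$, and $\infty$ on $\Delta\setminus\{0\}$. So $\mu^2$ continues analytically along every path in $\Delta\setminus\{0\}$ and omits $0$, $1$, and $\infty$. The modular function $\lambda$ is a covering of $\C\setminus\{0,1\}$ by the half-plane, so $L$ also continues, with $\re L>0$. Hence $G$ continues along every such path. As $G$ is analytic at $0$ and $\Delta$ is simply connected, $G$ is analytic on $\Delta$.

\step{Step 2: the singularity.}
As $g\to1/12$ in $\Delta$, we have $\mu^2=\frac2{27}s^3(1+O(s))$. Using $\mathbf K'/\mathbf K=\frac2\pi\log(4/\mu)+O(\mu^2)$, we get
\[
\frac1L=\frac3{4\pi^2}\log\frac1{1-12g}+\mathrm{const}+O(s).
\]
In particular $\arg L\to0$. Apply Poisson summation to $\sum_{m\in\Z}\psi(mL)$. In the terms with non-zero frequency, shift the contour $L\R$ by $\pm i$, which is allowed because $1<\pi/3$. These terms then contribute $O(|L|^{-1}e^{-2\pi\re(1/L)})$ in total. As $3/(2\pi)>1/3$, we conclude that
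\[
G(g)=\frac3{4\pi^2}\Big(\int_0^\infty\psi(u)\,du\Big)\log\frac1{1-12g}+\mathrm{const}+O\big(|1-12g|^{1/3}\big).
\]

By the transfer theorem \cite[Chapter VI]{FS}, the coefficient of $g^n$ in $G$ is asymptotic to $\frac3{4\pi^2}\frac{12^n}n\int_0^\infty\psi$. Dividing by $m_n/(2n)\sim12^n/(48n)$ shows that the corresponding probability tends to $\frac{36}{\pi^2}\int_0^\infty\psi$. By \eqref{eq-beta}, this is $9/(\pi^2k^2\binom{2k}k)$ for $\{\mcl N^n=k\}$ and $1/2$ for $\{\mcl N^n\geq1\}$. The last assertion follows from the self-duality of the model.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-lqg}]
Write $y=\im\tau$. The measure $\mathfrak m$ is proportional to $\sqrt y\,|\eta|^2\,d^2\tau/y^2$ on a fundamental domain $\mcl F$. Primitive vectors up to sign correspond to the cosets of the stabilizer of $\infty$ in $\mathrm{PSL}_2(\Z)$. So a sum over them unfolds an integral over $\mcl F$ to one over the strip $\{0<\re\tau<1\}$.

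Let $k\geq1$. Use \eqref{eq-density}, then $t^{-1/2}=\pi^{-1/2}\int_0^\infty s^{-1/2}e^{-st}ds$, then \eqref{eq-laplace} and \eqref{eq-beta}. This gives
\[
\int_{\mcl F}\PP_\tau[N=k]\sqrt y\,|\eta|^2\,\frac{d^2\tau}{y^2}=\frac{\sqrt{2\pi}}k\int_0^\infty\frac{\widetilde\rho_{2k}(t)}{\sqrt t}\,dt=\frac{\sqrt6}{\pi k}\int_0^\infty\frac{du}{(2\cosh u)^{2k}}=\frac{\sqrt6}{2\pi k^2\binom{2k}k}.
\]
The hyperbolic area of $\mcl F$ is $\pi/3$, so the same unfolding gives
\[
\int_{\mcl F}\vartheta(r)\sqrt y\,|\eta|^2\,\frac{d^2\tau}{y^2}=\sqrt r\Big(\frac\pi3+\sum_{l\neq0}\frac1{\pi rl^2}\Big)=\frac\pi3\Big(\sqrt r+\frac1{\sqrt r}\Big).
\]
By Lemma~\ref{lem-euler}, the total mass of $\sqrt y\,|\eta|^2\,d^2\tau/y^2$ is therefore $\pi/(3\sqrt6)$. Dividing by it gives $9/(\pi^2k^2\binom{2k}k)$, in agreement with Theorem~\ref{thm-maps}. The case $k=0$ follows from \eqref{eq-beta} by taking complements.
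\end{proof}

\appendix

\section{Index of notation}

\begin{itemize}
\item $N^n$, $V^n$: number of black wrapping clusters on the flat torus, and their class; Section 1.2.
\item $\mcl N^n$: number of primal wrapping clusters on the random map; Section 1.2.
\item $Z_\tau$: Coulomb gas weight; \eqref{eq-Z}.
\item $\rho_j$: density of minus the log conformal radius of the $j$th $\CLE_6$ loop; Section~\ref{sec-inputs}.
\item $F$, $K$, $I$, $O$: ring, filled ring, inner domain, and outer domain; Section~\ref{sec-rings}.
\item $M^n(A)$, $p_j$: number of positive interfaces in $A$, and its limit law; Proposition~\ref{prop-annuli}.
\item $\mcl W$: limiting intensity measure of rings; Proposition~\ref{prop-W}.
\item $\mcl S$, $\Phi_q$: shape measure, and the map from the torus to the disk; Section~\ref{sec-trace}.
\item $\mcl Q_{k,q}$: disintegration of the law of $Y_k$; \eqref{eq-Q}.
\end{itemize}

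\begin{thebibliography}{99}

\bibitem{AB} M. Aizenman and A. Burchard. H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.} 99 (1999).

\bibitem{ARS} M. Ang, G. Remy, and X. Sun. The moduli of annuli in random conformal geometry. arXiv:2203.12398.

\bibitem{Arg} L.-P. Arguin. Homology of Fortuin--Kasteleyn clusters of Potts models on the torus. \emph{J. Stat. Phys.} 109 (2002).

\bibitem{AtB} M. F. Atiyah and R. Bott. A Lefschetz fixed point formula for elliptic complexes I. \emph{Ann. of Math.} 86 (1967).

\bibitem{BJ} G. Baverez and A. Jego. The CFT of SLE loop measures and the Kontsevich--Suhov conjecture. arXiv:2407.09080.

\bibitem{BC} E. A. Bender and E. R. Canfield. The asymptotic number of rooted maps on a surface. \emph{J. Combin. Theory Ser. A} 43 (1986).

\bibitem{BM} J. Bettinelli and G. Miermont. Compact Brownian surfaces II. Orientable surfaces. arXiv:2212.12511.

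\bibitem{BBG} G. Borot, J. Bouttier, and E. Guitter. Loop models on random maps via nested loops: the case of domain symmetry breaking and application to the Potts model. \emph{J. Phys. A} 45 (2012).

\bibitem{BG} G. Borot and E. Garcia-Failde. Nesting statistics in the $O(n)$ loop model on random maps of arbitrary topologies. arXiv:1609.02074.

\bibitem{BdT} C. Boutillier and B. de Tili\`ere. Loop statistics in the toroidal honeycomb dimer model. \emph{Ann. Probab.} 37 (2009).

\bibitem{Budd} T. Budd. Winding of simple walks on the square lattice. \emph{J. Combin. Theory Ser. A} 172 (2020).

\bibitem{CN} F. Camia and C. M. Newman. Two-dimensional critical percolation: the full scaling limit. \emph{Comm. Math. Phys.} 268 (2006).

\bibitem{CP} A. Chavez and D. Pickrell. Werner's measure on self-avoiding loops and welding. \emph{SIGMA} 10 (2014).

\bibitem{DRV} F. David, R. Rhodes, and V. Vargas. Liouville quantum gravity on complex tori. \emph{J. Math. Phys.} 57 (2016).

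\bibitem{DSZ} P. Di Francesco, H. Saleur, and J.-B. Zuber. Relations between the Coulomb gas picture and conformal invariance of two-dimensional critical models. \emph{J. Stat. Phys.} 49 (1987).

\bibitem{Eyn} B. Eynard. \emph{Counting Surfaces}. Birkh\"auser, 2016.

\bibitem{EK} B. Eynard and C. Kristjansen. Exact solution of the $O(n)$ model on a random lattice. \emph{Nuclear Phys. B} 455 (1995).

\bibitem{FS} P. Flajolet and R. Sedgewick. \emph{Analytic Combinatorics}. Cambridge University Press, 2009.

\bibitem{GPS} C. Garban, G. Pete, and O. Schramm. Pivotal, cluster, and interface measures for critical planar percolation. \emph{J. Amer. Math. Soc.} 26 (2013).

\bibitem{GM} E. Gwynne and J. Miller. Convergence of percolation on uniform quadrangulations with boundary to SLE$_6$ on $\sqrt{8/3}$-Liouville quantum gravity. arXiv:1701.05175.

\bibitem{HS} N. Holden and X. Sun. Convergence of uniform triangulations under the Cardy embedding. \emph{Acta Math.} 230 (2023).

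\bibitem{LPS} R. Langlands, P. Pouliot, and Y. Saint-Aubin. Conformal invariance in two-dimensional percolation. \emph{Bull. Amer. Math. Soc.} 30 (1994).

\bibitem{MKP} A. Morin-Duchesne, A. Kl\"umper, and P. A. Pearce. Critical site percolation on the triangular lattice: from integrability to conformal partition functions. \emph{J. Stat. Mech.} (2023).

\bibitem{NZ} M. E. J. Newman and R. M. Ziff. Efficient Monte Carlo algorithm and high-precision results for percolation. \emph{Phys. Rev. Lett.} 85 (2000).

\bibitem{Nol} P. Nolin. Near-critical percolation in two dimensions. \emph{Electron. J. Probab.} 13 (2008).

\bibitem{Pin} H. T. Pinson. Critical percolation on the torus. \emph{J. Stat. Phys.} 75 (1994).

\bibitem{PM} G. Pruessner and N. R. Moloney. Winding clusters in percolation on the torus and the M\"obius strip. \emph{J. Stat. Phys.} 115 (2004).

\bibitem{Rue} D. Ruelle. Zeta-functions for expanding maps and Anosov flows. \emph{Invent. Math.} 34 (1976).

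\bibitem{SSW} O. Schramm, S. Sheffield, and D. B. Wilson. Conformal radii for conformal loop ensembles. \emph{Comm. Math. Phys.} 288 (2009).

\bibitem{SS} O. Schramm and S. Smirnov. On the scaling limits of planar percolation. \emph{Ann. Probab.} 39 (2011).

\bibitem{Smi} S. Smirnov. Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits. \emph{C. R. Acad. Sci. Paris S\'er. I} 333 (2001).

\bibitem{SW} S. Smirnov and W. Werner. Critical exponents for two-dimensional percolation. \emph{Math. Res. Lett.} 8 (2001).

\bibitem{SXZ} X. Sun, S. Xu, and Z. Zhuang. Annulus crossing formulae for critical planar percolation. Preprint, 2024.

\bibitem{Wer} W. Werner. The conformally invariant measure on self-avoiding loops. \emph{J. Amer. Math. Soc.} 21 (2008).

\end{thebibliography}

\end{document}
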